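\documentclass[runningheads,11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\begin{document}

\title{Approximating maximum path covers to $\frac54+\epsilon$ on digraphs and to $\frac{11}{10}+\epsilon$ on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Approximating Maximum Path Covers}
\institute{}
\maketitle

\begin{abstract}
This paper studies how to cover a graph by vertex-disjoint paths with as many edges as possible. For every fixed $\epsilon>0$, we give a deterministic polynomial time algorithm with performance ratio $\frac54+\epsilon$ on directed graphs and $\frac{11}{10}+\epsilon$ on undirected graphs. Consequently, the traveling salesman problem with distances one and two can be approximated to $\frac65+\epsilon$ in the asymmetric case and to $\frac{12}{11}+\epsilon$ in the symmetric case. This improves the ratio $\frac54$ of Bl\"aser from 2004 and the ratio $\frac87$ of Berman and Karpinski from 2006. The algorithm is a local search whose exchanges have logarithmic size and bounded bandwidth. An example shows that, on directed graphs, exchanges of constant size cannot beat the previous ratio. We also approximate the Maximum Internal Spanning Tree problem to $\frac{11}{10}+\epsilon$ on graphs whose minimum degree exceeds a constant depending on $\epsilon$.
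\end{abstract}

\section{Introduction}

The \emph{Maximum Path Cover} problem, MPC for short, asks for vertex-disjoint paths in a graph or a digraph with the largest total number of edges. It contains the Hamilton path problem. It is also the maximization form of the traveling salesman problem with distances one and two, written (1,2)-TSP in the symmetric case and (1,2)-ATSP in the asymmetric case.

Our starting point is the work of Li and Zhu \cite{LZ} on the \emph{Maximum Internal Spanning Tree} problem, MIST. They bounded the number of internal vertices of a spanning tree by the size of a maximum path cover, and obtained the ratio $\frac43$ from a maximum path-cycle cover. They also reduced MPC to MIST, so that MIST cannot be approximated better than MPC, and they named the cycle components of the cover as the obstacle to further progress. Chen et al.\ \cite{CHGW} later reached $\frac{17}{13}$ for MIST. For vertex weighted MIST, Zhang and Zhang \cite{ZZ} recently reached $\frac{10}{7}$.

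Short cycles are also the obstacle for (1,2)-TSP. Papadimitriou and Yannakakis \cite{PY} proved this problem Max-SNP-hard and gave the ratio $\frac76$. Bl\"aser and Shankar Ram \cite{BR} improved it to $\frac{65}{56}$. Berman and Karpinski \cite{BK} obtained $\frac87$ by local search, and their method gives $\frac76$ for MPC. Adamaszek et al.\ \cite{AMP} gave a faster algorithm with ratio $\frac87$. Noguchi and Terao \cite{NT} recently gave an approximation scheme for path-cycle covers without cycles of length at most four. On the negative side, it is NP-hard to approximate (1,2)-TSP below $\frac{2639}{2634}$ \cite{LSZ}.

As for (1,2)-ATSP, Vishwanathan \cite{Vi} gave the ratio $\frac{17}{12}$, and Bl\"aser and Siebert \cite{BS} gave $\frac43$. In 2004, Bl\"aser \cite{Bl} approximated MPC on digraphs to $\frac43$, and hence (1,2)-ATSP to $\frac54$. Paluch \cite{Pa} achieved the same ratios combinatorially. To our knowledge, the ratios of \cite{BK,Bl} are the best published ones.

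In this paper, we improve both by one algorithm.

\begin{theorem}\label{main}
For every fixed $\epsilon>0$, MPC can be approximated in deterministic polynomial time to $\frac54+\epsilon$ on digraphs and to $\frac{11}{10}+\epsilon$ on graphs.
\end{theorem}

\begin{theorem}\label{tsp}
For every fixed $\epsilon>0$, (1,2)-ATSP can be approximated to $\frac65+\epsilon$, and (1,2)-TSP to $\frac{12}{11}+\epsilon$, in deterministic polynomial time.
\end{theorem}

The analysis has three steps. First, we move the current cover towards an optimal one by small exchanges which do not decrease its size. Where this is no longer possible, an endpoint that lacks an optimal edge is trapped in a short cycle. Second, we build from these cycles an auxiliary graph in which every subgraph with more edges than nodes yields a larger cover. Third, we choose such a subgraph so that it has bounded bandwidth together with all the preparatory exchanges on which it depends. The whole improvement can then be found by color-coding \cite{AYZ}.

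Several of these ideas have earlier sources. Improvements of logarithmic size, taken from a subgraph with two cycles, go back to Berman and F\"urer \cite{BF}. Sviridenko and Ward \cite{SW} and Cygan \cite{Cy} found improvements of logarithmic size for set packing by color-coding, and Cygan's search over exchanges of bounded pathwidth is the closest to ours. Exchanges that preserve the size appear in the analysis of local search for matroid matching \cite{LSV}, and tracing back a bounded number of local rounds is standard for local algorithms \cite{NO}. We also use the rotations of P\'osa \cite{Po} and a counting argument in the style of Rosenfeld \cite{Ro}.

The paper is organized as follows. Section \ref{prelim} fixes the notation. Section \ref{bound} bounds a maximum path cover in terms of the auxiliary graph. Section \ref{reduce} reduces an arbitrary cover to one on which this bound is useful. Section \ref{algo} gives the algorithm and an example. Section \ref{apps} treats tours and spanning trees, and Section \ref{concl} concludes.

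\section{Preliminaries}\label{prelim}

Let $G$ be a simple graph or digraph with $n\ge2$ vertices. A digraph may contain two opposite arcs, which form a cycle of length two. Arcs are also called edges, and paths and cycles of a digraph are directed. Put
\[
h=4 \text{ if $G$ is a digraph},\qquad h=10 \text{ if $G$ is a graph}.
\]
We identify a spanning subgraph with its edge set. It is a \emph{path-cycle cover} if every component is a path or a cycle, and a \emph{path cover} if every component is a path. A single vertex counts as a path. A vertex of a path is \emph{inner} if it is not an endpoint.

Fix $0<\epsilon<\frac1{10}$ and let $g=\lceil1/\epsilon\rceil$. A \emph{constant} may depend on $\epsilon$. A \emph{$g$-cover} is a path-cycle cover in which every cycle has more than $g$ edges. Deleting one edge from each cycle turns a $g$-cover $A$ into a path cover with at least $(1-\epsilon)|A|$ edges.

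For the analysis, fix a maximum path cover $O$ and a $g$-cover $A$. A \emph{cover} will mean a $g$-cover contained in $A\cup O$. Let $\Gamma$ be the undirected graph underlying $A\cup O$. Its maximum degree is at most four. For a vertex set $S$, let $N_t(S)$ be the set of vertices at distance at most $t$ from $S$ in $\Gamma$. Thus $|N_t(v)|\le4^{t+1}$. An edge is \emph{inside} a set if both its ends belong to that set. The symbol $\triangle$ denotes symmetric difference.

\begin{lemma}\label{local}
Let $B,B',C$ be covers. If $B\triangle B'$ is inside $S$, and $C$ has the same edges as $B$ inside $N_g(S)$, then $C\triangle(B\triangle B')$ is a cover of size $|C|+|B'|-|B|$.
\end{lemma}

\begin{proof}
The new edge set agrees with $B'$ inside $N_g(S)$. Only degrees in $S$ change, and a new cycle with at most $g$ edges would be inside $N_g(S)$. \qed
\end{proof}

To compare a cover $B$ with $O$, give every vertex two \emph{slots}. Each edge of $B$ occupies one slot at each of its ends, and different edges of $B$ occupy different slots. The same holds for $O$. In a digraph, one slot is for the entering arc and the other for the leaving arc. In a graph, we assign the slots so that an edge of $B\cap O$ uses the same slots for $B$ and for $O$, and so that at each vertex as many slots as possible are shared.

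A \emph{gap} is a slot occupied by $O$ but not by $B$. In a graph, the number of gaps at $v$ is $\max\{0,\deg_O(v)-\deg_B(v)\}$. In both cases, there are at least $2(|O|-|B|)$ gaps in total. Define
\[
\Psi(B)=5\,|O\setminus B|+(\text{the number of gaps of }B).
\]
Then $0\le\Psi(B)\le7|O|$. Deleting an edge creates at most two gaps, so
\begin{equation}\label{drop}
|B'\cap O|>|B\cap O|\ \text{ and }\ |B\setminus B'|\le2
\quad\Longrightarrow\quad \Psi(B')<\Psi(B).
\end{equation}

A \emph{$t$-move at $u$} replaces $B$ by a cover $B'$ such that $|B'|\ge|B|$, $\Psi(B')<\Psi(B)$, and $B\triangle B'$ is inside $N_t(u)$. The vertex $u$ is \emph{$t$-stable} if there is no such move, and \emph{stable} if it is $3g$-stable. A gap at a stable vertex is \emph{settled}. Moves depend on $O$ and are used only in the analysis.

\section{A bound for the number of edges of a maximum path cover}\label{bound}

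Throughout this section, $B$ is a cover and $\tau$ is its number of settled gaps. We first describe $B$ near a gap.

\begin{lemma}\label{chord}
Let $u$ be a $g$-stable vertex with a gap. In a digraph, let $e$ be the arc of $O$ in that gap. In a graph, let $e$ be any edge of $O\setminus B$ at $u$. Let $v$ be the other end of $e$.
\begin{itemize}
\item[$(1)$] The vertex $u$ is an endpoint of a path component $P$ of $B$. The vertex $v$ is inner in $P$ and is among the $g$ vertices of $P$ nearest to $u$.
\item[$(2)$] The edge of $P$ at $v$ on the side away from $u$ is not in $O$, and shares its slot at $v$ with $e$.
\item[$(3)$] In a graph, $\deg_O(u)=2$, and the edge of $P$ at $v$ on the side towards $u$ is in $O$.
\end{itemize}
\end{lemma}

\begin{proof}
Add $e$ to $B$. If the degree condition now fails at $v$, restore it by deleting one edge of $B\setminus O$ at $v$. This is possible because $O$ satisfies the degree condition. By (\ref{drop}) and the stability of $u$, the result has a cycle with at most $g$ edges, which must contain $e$. So $v$ lies on the path $P$ ending at $u$, at most $g-1$ steps from $u$.

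If $v$ were the other endpoint, $P+e$ would be a cycle. This cycle has an edge outside $O$, and exchanging that edge for $e$ would be a $g$-move. This proves (1). In a digraph, (2) follows because $e$ and the edge in question both enter $v$ or both leave $v$.

In a graph, $u$ has degree one in $B$ and has a gap, so $\deg_O(u)=2$. Let $w$ be the neighbor of $v$ on $P$ towards $u$. Replacing $vw$ by $uv$ turns $P$ into another path. If $vw\notin O$, this is a $g$-move. Hence the two edges of $O$ at $v$ are $uv$ and $vw$, which proves (2) and (3). \qed
\end{proof}

We call $e$ a \emph{chord}, $v$ its \emph{pivot}, and the edge in (2) its \emph{stem}. The cycle formed by $e$ and the part of $P$ between $v$ and $u$ is its \emph{ring}. The chord, pivot, stem and ring of a settled gap are those of the edge of $O$ occupying it.

Suppose a path $u_1\ldots u_\ell$ of some cover has chords $u_ju_1$ and $u_\ell u_i$ with $1<i\le j<\ell$, and their stems $u_ju_{j+1}$ and $u_{i-1}u_i$ are not in $O$. We say that these chords \emph{cross}. Replacing the two stems by the two chords gives the path
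\begin{equation}\label{cross}
u_{j+1}\ldots u_\ell\; u_i\ldots u_j\; u_1\ldots u_{i-1}.
\end{equation}
This keeps the size of the cover and, by (\ref{drop}), decreases $\Psi$.

\begin{lemma}\label{disjoint}
The rings of different settled gaps are vertex-disjoint.
\end{lemma}

\begin{proof}
Two rings that meet belong to the two ends of one path. That path has fewer than $2g$ vertices, and the two chords cross. Then (\ref{cross}) is a $3g$-move at either endpoint. \qed
\end{proof}

The next lemma accounts for the better ratio on undirected graphs.

\begin{lemma}\label{common}
If $G$ is a graph, then $|B\cap O|\ge3\tau$.
\end{lemma}

\begin{proof}
Consider a settled gap at an endpoint $u$ of a path $P$, with chord $uv$. Let $w$ be the neighbor of $v$ on $P$ towards $u$, so that $vw\in B\cap O$. The \emph{rotation} at $u$ produces the cover $\widetilde B=B+uv-vw$. It has the same size and as many edges of $O$ as $B$. The gap at $u$ disappears, and only $w$ can acquire a gap. Since $u$ is stable, $w$ does acquire one, and $\Psi(\widetilde B)=\Psi(B)$. Moreover, $w$ is $g$-stable in $\widetilde B$, since the rotation followed by a $g$-move at $w$ would be a $3g$-move at $u$.

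By Lemma \ref{chord}, both $u$ and $w$ have degree two in $O$. As $O$ is a path cover, it contains a path $v'uvwv''$ on five distinct vertices. We choose three edges:
\begin{itemize}
\item[(a)] the edge $vw$;
\item[(b)] the edge $uv'$ if it is in $B$, and otherwise the edge of $P$ at the pivot $v'$ towards $u$;
\item[(c)] the edge $wv''$ if it is in $\widetilde B$, and otherwise the edge of the rotated path at the pivot $v''$ towards $w$.
\end{itemize}
All three are in $O$ by Lemma \ref{chord}. Edge (b) contains $v'$ and edge (c) contains $v''$, and these vertices are four steps apart on a path of $O$. So the three edges are distinct and none is $uv$. Hence they all belong to $B\cap O$.

Call $v$, and those of $v',v''$ which occurred as pivots, the pivots of this end of $P$. They are among the $g$ vertices of $P$ nearest to $u$. The three edges lie in the part of $P$ between $u$ and the farthest of these pivots.

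It remains to show that these parts are disjoint when both ends of $P$ have settled gaps. This is clear if $P$ has at least $2g$ vertices. Otherwise $V(P)\subseteq N_{2g}(u)$. Draw $P$ with $u$ on the right, and let $z$ be the pivot of the gap at the left end. By Lemma \ref{disjoint}, $z$ is strictly to the left of $v$. We may therefore rotate at either end, at both or at neither. The four resulting covers have the same size and the same value of $\Psi$. They also have the same subpath from $z$ to $v$, and the same vertex sets to its left and to its right. Since $u$ is stable in $B$, in each of the four covers both endpoints of the path are $g$-stable and no two chords cross.

Every pivot of the right end is thus strictly to the right of $z$, and every pivot of the left end is strictly to the left of $v$. So the leftmost pivot $p$ of the right end and the rightmost pivot $q$ of the left end both lie on the common subpath. They occur together as pivots in one of the four covers. Hence $q$ is strictly to the left of $p$. \qed
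\end{proof}

We now define the auxiliary graph. Order the vertices of $G$ by listing the paths of $O$ one after another, following their direction if $G$ is a digraph. Each edge of $O$ then has an earlier end, its \emph{tail}, and a later end, its \emph{head}. A vertex is the tail of at most one edge of $O$.

For each settled gap, let $y$ be the first vertex of its ring in this order. The two ring edges at $y$ occupy different slots. Choose one whose slot at $y$ is not occupied by an edge of $O$ with tail $y$, and call it the \emph{key} of the gap. The key is not in $O$, because otherwise $y$ would be its tail. So it belongs to $B\setminus O$. By Lemma \ref{disjoint}, the keys are distinct and no key is a stem of a settled gap. The two ends of a path may have the same stem.

The \emph{exchange graph} $Q$ is a multigraph whose nodes are the keys and the stems of the settled gaps. Its edges are edges of $O\setminus B$ of two kinds.
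\begin{itemize}
\item[(i)] The chord of a settled gap joins its key to its stem.
\item[(ii)] An edge of $O\setminus B$ whose two slots are both occupied by nodes joins those nodes. We call it a \emph{link}.
\end{itemize}
We make one exception. If a path has two settled gaps with different stems, we choose one of these stems and omit the link, if any, in its slot at the end other than its pivot. Every node of $Q$ has degree at most three.

\begin{lemma}\label{exchange}
Let $X$ be a subgraph of $Q$ with more edges than nodes, and let $S\subseteq V(G)$ consist of the ends of its nodes. There is a cover $B'$ with $|B'|>|B|$ such that $B\triangle B'$ is inside $N_g(S)$.
\end{lemma}

\begin{proof}
For each key in $X$, add its stem and its chord to $X$ if they are missing. There are still more edges than nodes. Let $B'=(B\setminus V(X))\cup E(X)$. Then $|B'|>|B|$ and all changes are inside $N_g(S)$. Each added edge occupies slots which were gaps or have been vacated, so $B'$ is a path-cycle cover. We show that it has no new cycle.

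First delete the nodes of $X$ and add only its chords. The cycles of $B$ are untouched. A path $P$ of $B$ falls into paths of three possible types: a piece containing an endpoint of $P$ at which no chord was added; a piece between two different deleted stems; and a ring with its key deleted. A piece of the first type has a slot, at that endpoint, which no link occupies. A piece of the second type has such a slot by the exception above. So neither can be part of a cycle of $B'$.

A new cycle would therefore alternate between $q\ge1$ links and $q$ rings with their keys deleted. Each of these rings is attached at the two slots of its key. By the choice of the key, the link attached at the first vertex of the ring has its head there. This accounts for all $q$ heads, so the link attached at the other end of the key has its tail there. Hence the first vertex of each ring precedes the first vertex of the next ring around the cycle, which is impossible. \qed
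\end{proof}

\begin{theorem}\label{count}
If $B$ has $\mu$ vertices which are not stable, then
\[
h|O|\le(h+1)|B|+\big(|E(Q)|-|V(Q)|\big)+12\mu .
\]
\end{theorem}

\begin{proof}
Put $s=|O|-|B|$. At most $2\mu$ gaps are not settled, so $\tau\ge2s-2\mu$. Let $\pi$ be the number of paths having two settled gaps with different stems, and let $\sigma$ be the number of edges of $B\setminus O$ which are not nodes.

If an edge of $O\setminus B$ is not in $Q$, then it occupies a gap which is not settled, or shares a slot with one of these $\sigma$ edges, or was omitted. Thus $|E(Q)|\ge|O\setminus B|-2\mu-2\sigma-\pi$. Since $|V(Q)|=|B\setminus O|-\sigma$,
\begin{equation}\label{excess}
|E(Q)|-|V(Q)|\ge s-\sigma-\pi-2\mu .
\end{equation}

A path with one settled gap contains two nodes. A path with two settled gaps contains three nodes, or four if it is counted by $\pi$. So $|V(Q)|\ge\frac32\tau+\pi$. Using Lemma \ref{common} when $G$ is a graph, we get in both cases
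\[
|B|=|B\cap O|+|V(Q)|+\sigma\ \ge\ \frac{h-1}{2}\,\tau+\pi+\sigma\ \ge\ (h-1)(s-\mu)+\pi+\sigma .
\]
Adding (\ref{excess}) gives $|B|+|E(Q)|-|V(Q)|\ge hs-(h+1)\mu$, and the theorem follows. \qed
\end{proof}

\section{Reducing to an almost stable cover}\label{reduce}

Theorem \ref{count} is useful when almost all vertices are stable. We now reach such a cover from $A$, in a way that allows an improvement to be carried back to $A$.

\begin{lemma}\label{rounds}
There is a constant $R$ such that, for all $A$ and $O$, some cover $B$ has the following properties.
\begin{itemize}
\item[$(1)$] $|B|\ge|A|$, and at most $\epsilon|O|/3$ vertices are not stable in $B$.
\item[$(2)$] If $B'$ is a cover with $|B'|>|B|$ and $B\triangle B'$ is inside $S$, then there is a cover $A'$ with $|A'|>|A|$ such that $A\triangle A'$ is inside $N_R(S)$.
\item[$(3)$] If $|B|>|A|$, then there is a cover $A'$ with $|A'|>|A|$ such that $A\triangle A'$ is inside $N_R(v)$ for some vertex $v$.
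\end{itemize}
\end{lemma}

\begin{proof}
Start with $B_0=A$. As long as more than $\epsilon|O|/3$ vertices are not stable, perform the following round. Choose a maximal set of such vertices with pairwise distances greater than $7g$, and make a $3g$-move at each. By Lemma \ref{local}, these moves can be made together, and their effects on the size and on $\Psi$ add up.

A round decreases $\Psi$ by at least $\epsilon|O|/(3\cdot4^{7g+1})$. So there are at most $T=\lceil21\cdot4^{7g+1}/\epsilon\rceil$ rounds. Add empty rounds to have exactly $T$, let $B_t$ be the cover after round $t$, and put $B=B_T$. This gives (1).

Given a vertex set $S$, let $d_t=7g(T-t+1)$. Starting again from $A_0=A$, obtain $A_t$ from $A_{t-1}$ by repeating only those moves of round $t$ which were made at vertices of $N_{d_t}(S)$. We claim that $A_t$ is a cover which agrees with $B_t$ inside $N_{d_t-3g}(S)$.

This holds for $t=0$. For a repeated move at $u$ in round $t$, we have
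\[
N_{4g}(u)\subseteq N_{d_t+4g}(S)=N_{d_{t-1}-3g}(S),
\]
and no other move of that round changes an edge inside $N_{4g}(u)$. By induction and Lemma \ref{local}, the move is valid and changes the size by the same amount as before. A move that is not repeated changes no edge inside $N_{d_t-3g}(S)$. This proves the claim.

Thus $|A_T|\ge|A|$, and $A_T$ agrees with $B$ inside $N_{4g}(S)$. Also $A\triangle A_T$ is inside $N_R(S)$ for $R=7gT+3g$. For (2), take $A'=A_T\triangle(B\triangle B')$ and use Lemma \ref{local}. For (3), some move increased the size. Let $S$ consist of the vertex at which it was made, and take $A'=A_T$. \qed
\end{proof}

\section{How to find a large path cover}\label{algo}

If $A$ is small, then $Q$ has many more edges than nodes, and a subgraph with two cycles gives an improvement. But the improvement of $A$ also involves a neighborhood of that subgraph in $\Gamma$. Distant parts of the subgraph may be close in $\Gamma$, and then this neighborhood need not have bounded bandwidth. We first show how to avoid this.

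\subsection{Selection of a narrow subgraph}

\begin{lemma}\label{narrow}
For every $\delta>0$ and $\Delta\ge1$, there is $b=b(\delta,\Delta)$ with the following property. Let $Q$ be a nonempty multigraph of maximum degree at most three, with at most $n$ nodes and at least $(1+\delta)|V(Q)|$ edges. Let $\sim$ be a reflexive and symmetric relation on its nodes, under which each node is related to at most $\Delta$ nodes. Then $Q$ has a subgraph $X$ with more edges than nodes, whose nodes can be given integer levels between $0$ and $b\log_2n$ so that each level has at most $b$ nodes, and the levels of related nodes differ by at most $b$.
\end{lemma}

\begin{proof}
Take a nonempty subgraph with at least $1+\delta$ times as many edges as nodes, and with as few nodes as possible. It is connected, has minimum degree at least two, and is not a cycle. It has no path of $k=\lceil1/\delta\rceil$ nodes of degree two, since deleting these would remove only $k+1\le(1+\delta)k$ edges. So it is a subdivision of a cubic multigraph $H$, possibly with loops, in which each edge is subdivided fewer than $k$ times.

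Let each vertex of $H$ \emph{own} itself, and let each subdividing node be owned by one end of its edge. Write $x\approx y$ if $x$ and $y$ own related nodes. A vertex owns at most $3k$ nodes, so it is related under $\approx$ to at most $\Delta'=3k\Delta$ vertices. It suffices to prove the conclusion for $H$ and $\approx$, because each subdividing node can take the level of its owner.

Let $\theta(t)=c\,(4/3)^t/(t+1)^3$, where the absolute constant $c$ is such that $\theta(t)\ge3$ for all $t\ge0$. Choose an integer $D$ with
\begin{equation}\label{D}
3c\Delta'\sum_{d\ge D}(8/9)^{d-1}\le\tfrac12
\qquad\text{and}\qquad D>192c\Delta' .
\end{equation}
A walk is \emph{non-backtracking} if it never traverses an edge and then immediately traverses it in reverse. Such a walk $x_0\ldots x_t$ in $H$ is \emph{good} if $x_i\not\approx x_j$ whenever $|i-j|\ge D$. Subwalks of good walks are good. Let $W_t$ be the number of good walks of length $t$, and let $a_t$ be the largest number of them with a given first and a given last vertex. Let $\ell\ge1$ be the least integer with $a_\ell\ge\theta(\ell)$, or $\ell=\infty$ if there is none.

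\smallskip
(1) \emph{We have $\ell=O(\log n)$.} We show by induction that $W_{t+1}\ge\frac32W_t$ for all $t<\ell$. The good walks of length $t$ have at least $2W_t$ non-backtracking extensions by one edge. If an extension is not good, then $x_{t+1}\approx x_{t+1-d}$ for some $D\le d\le t+1$. It is determined by its initial part of length $t+1-d$, the vertex $x_{t+1}$, the way of entering $x_{t+1}$, and a good walk of length $d-1$ between two known vertices. For a given $d$, the number of these extensions is at most
\[
W_{t+1-d}\cdot\Delta'\cdot3\cdot\theta(d-1)\le3c\Delta'(8/9)^{d-1}W_t .
\]
By (\ref{D}), their total number is at most $W_t/2$, which completes the induction. Hence $(3/2)^t\le W_t\le n^2c(4/3)^t$ for all $t<\ell$, and (1) follows.

\smallskip
Fix a family $\mathcal F$ of $a_\ell\ge3$ good walks of length $\ell$ with the same first and the same last vertex. The \emph{depth} of position $i$ on such a walk is $\min\{i,\ell-i\}$.

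(2) \emph{There are three distinct walks in $\mathcal F$ such that, whenever two positions on different walks carry related vertices, both have depth less than $D$.} If $\ell<2D$, any three walks will do. Otherwise, choose three walks from $\mathcal F$ independently and uniformly at random. By the minimality of $\ell$, a random walk has a specified vertex at a position $i$ of depth $j\ge1$ with probability at most
\[
\frac{\theta(i)\theta(\ell-i)}{\theta(\ell)}
=\frac{c(\ell+1)^3}{(i+1)^3(\ell-i+1)^3}\le\frac{8c}{(j+1)^3}.
\]
A walk has at most two positions of depth $j$, and at most $2(j+1)$ positions of depth at most $j$. Summing over the six ordered pairs of walks and over the larger of the two depths, the required property fails with probability at most
\[
6\sum_{j\ge D}2\cdot2(j+1)\cdot\Delta'\cdot\frac{8c}{(j+1)^3}\le\frac{192c\Delta'}{D}<1 .
\]
Three walks with this property are distinct, because they have positions of depth $D$ and $\approx$ is reflexive.

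\smallskip
Let $X$ be the union of the three walks. In a connected multigraph with at most one cycle, there are at most two non-backtracking walks of a given length between two given vertices. Indeed, such a walk either is the unique shortest path, avoiding the edges of the cycle, or is determined by its direction around the cycle. So $X$ has more edges than vertices.

Give each vertex of $X$ the depth of one of its occurrences as its level. Each level has at most six vertices. Related vertices have levels differing by less than $D$. This follows from goodness if the chosen occurrences are on one walk, and from (2) otherwise. \qed
\end{proof}

\subsection{Assembling an improvement}

A \emph{pattern of width $\beta$} is a graph or digraph, according to the type of $G$, on vertices $1,\ldots,p$, where $p\le\beta\log_2n$ and $|i-j|\le\beta$ for every edge $ij$. Each edge is marked \emph{kept}, \emph{removed} or \emph{added}. Each vertex is labeled with a degree in $\{0,1,2\}$, or, in a digraph, with an in-degree and an out-degree in $\{0,1\}$.

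An \emph{embedding} maps the vertices of the pattern injectively into $V(G)$. Kept and removed edges must go to edges of $A$, added edges must go to edges of $E(G)\setminus A$, and each label must equal the degree of the image in $A$. To \emph{apply} an embedding is to delete from $A$ the images of the removed edges and to insert the images of the added edges.

\begin{lemma}\label{pattern}
There is a constant $\beta$ with the following property. If $|A|<(\frac{h}{h+1}-\epsilon)|O|$, then some pattern of width $\beta$ has an embedding, and applying any embedding of this pattern gives a $g$-cover larger than $A$.
\end{lemma}

\begin{proof}
Take $R$ and $B$ from Lemma \ref{rounds}. We first find a larger cover $A'$ and a set $W$ containing the ends of all edges of $A\triangle A'$, such that the subgraph of $\Gamma$ induced by $U=N_g(W)$ has $O(\log n)$ vertices and bounded bandwidth. If $|B|>|A|$, this follows from Lemma \ref{rounds}(3), with $U$ of constant size.

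Suppose $|B|=|A|$. Theorem \ref{count} gives
\[
|E(Q)|-|V(Q)|\ge(h+1)\epsilon|O|-4\epsilon|O|\ge\epsilon|O|\ge\epsilon|V(Q)| ,
\]
and $Q$ is nonempty. Put $R'=R+2g$. Relate two nodes of $Q$ if they have ends at distance at most $2R'+1$ in $\Gamma$. Each node is related to a bounded number of nodes. Let $X$ be given by Lemma \ref{narrow} with $\delta=\epsilon$, and let $S$ be the set of ends of its nodes. Lemmas \ref{exchange} and \ref{rounds}(2) give a cover $A'$ with $|A'|>|A|$ such that $A\triangle A'$ is inside $W=N_{R+g}(S)$.

Give each vertex of $U=N_{R'}(S)$ the level of a node of $X$ having an end within distance $R'$ of it. Each level receives a bounded number of vertices. Vertices adjacent in $\Gamma$ take their levels from related nodes, so their levels differ by at most $b$. Sorting $U$ by level gives the required ordering.

In either case, form a pattern on $U$. Its kept, removed and added edges are the edges inside $U$ of $A\cap A'$, $A\setminus A'$ and $A'\setminus A$, and its labels are the degrees in $A$. It has bounded width, and the identity is an embedding.

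Now take any embedding. If a vertex lies in $N_{g-1}(W)$, all its edges in $A$ belong to the pattern. By injectivity and the degree labels, all edges of $A$ at its image are then images of pattern edges. In particular, applying the embedding respects the degree conditions, and it increases the size.

Suppose it creates a cycle with at most $g$ edges. This cycle contains the image of an added edge, whose ends are images of vertices of $W$. Follow the cycle from there. After $i<g$ steps we are at the image of a vertex of $N_i(W)$, so the next edge is the image of a kept or an added edge. The whole cycle is therefore the image of a cycle of $A'$, a contradiction. \qed
\end{proof}

\begin{algorithm}
\caption{PathCover$(G,\epsilon)$.}
\begin{algorithmic}[1]
\REQUIRE A graph or digraph $G$.
\ENSURE A path cover of $G$.
\STATE $A\leftarrow\emptyset$;
\REPEAT
\STATE For each pattern of width $\beta$, find one embedding if there is any;
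\STATE If one of the embeddings found gives a larger $g$-cover, apply it to $A$;
\UNTIL{$A$ is unchanged}
\STATE Delete one edge from each cycle of $A$, and return the result.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{time}
For fixed $\epsilon$, PathCover runs in deterministic polynomial time and returns a path cover with at least $(\frac{h}{h+1}-2\epsilon)|O|$ edges.
\end{lemma}

\begin{proof}
By Lemma \ref{pattern}, the final $g$-cover has at least $(\frac{h}{h+1}-\epsilon)|O|$ edges. The last step loses at most an $\epsilon$ fraction of them.

There are at most $n+1$ iterations. There are at most $(4\cdot16^\beta)^p$ patterns on $p$ vertices, which is polynomial in $n$ because $p\le\beta\log_2n$.

To find an embedding, we use the following result \cite{AYZ,NSS}. For $p\le n$, one can construct, in time $2^{O(p)}n^{O(1)}$, a family of colorings of $V(G)$ with $p$ colors such that every set of $p$ vertices receives distinct colors under at least one of them. For each coloring, embed the pattern vertices $1,\ldots,p$ in order by dynamic programming, requiring distinct colors. A state records the images of the last $\beta$ vertices and the set of colors used. There are at most $2^pn^\beta$ states at each step, and every condition on the next vertex can be checked from the state. \qed
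\end{proof}

Since $\frac{h}{h+1}$ is $\frac45$ on digraphs and $\frac{10}{11}$ on graphs, Theorem \ref{main} follows by rescaling $\epsilon$.

\subsection{An example}

This example shows why the exchanges must grow with $n$. Take a cubic Hamiltonian graph $H$ with Hamilton cycle $1,2,\ldots,2k$. Such graphs exist with arbitrarily large girth \cite{Sa}. The edges of $H$ outside the cycle form a perfect matching $M$. Let $G$ be the digraph on vertices $x_i,y_i$, $1\le i\le2k$, whose arcs are those of
\[
O=y_1x_1y_2x_2\ldots y_{2k}x_{2k}
\qquad\text{and}\qquad
A=\{x_iy_i:1\le i\le2k\}\cup\{y_ix_j:ij\in M,\ i<j\}.
\]
Then $O$ is a Hamilton path with $4k-1$ arcs. The set $A$ consists of the $k$ paths $x_iy_ix_jy_j$, and has $3k$ arcs.

Each arc of $O$ is incompatible with two arcs of $A$. The arc $x_iy_{i+1}$ shares a slot with $x_iy_i$ and with $x_{i+1}y_{i+1}$. The arc $y_ix_i$ forms a cycle of length two with $x_iy_i$, and shares a slot with the middle arc of its path in $A$. Regard the arcs of $A$ as nodes and the arcs of $O$ as edges joining these pairs. The resulting graph is $H$ with the edge $\{2k,1\}$ deleted and the edges of $M$ subdivided.

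An improvement of $A$ gives a subgraph with more edges than nodes, so it adds at least as many arcs as the girth of $H$. Thus local search with exchanges of any constant size can stop at the ratio $\frac{4k-1}{3k}$, which tends to $\frac43$.

\section{Tours and spanning trees}\label{apps}

\begin{proof}[of Theorem \ref{tsp}]
Let $G$ consist of the edges of length one, let $m^*$ be the size of its maximum path cover, and let $L^*\ge n$ be the length of an optimal tour. The edges of length one in a tour form a path cover, after deleting one edge if they form the whole tour. Hence $L^*\ge2n-m^*-1$.

Let $\alpha=\frac{h}{h+1}-2\epsilon$. PathCover returns at least $\alpha m^*$ edges. Joining its paths in any cyclic order gives a tour of length at most
\[
2n-\alpha m^*\le L^*+1+(1-\alpha)n\le\Big(1+\frac1{h+1}+2\epsilon+\frac1n\Big)L^* .
\]
Instances with $n<1/\epsilon$ are solved exactly. Rescaling $\epsilon$ completes the proof. \qed
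\end{proof}

We now return to the problem of Li and Zhu.

\begin{corollary}\label{mist}
For every fixed $\epsilon>0$ there is $d$ such that MIST can be approximated to $\frac{11}{10}+\epsilon$ in polynomial time on connected graphs of minimum degree at least $d$.
\end{corollary}

\begin{proof}
As observed in \cite{LZ}, a spanning tree has no more internal vertices than a maximum path cover has edges. Indeed, root the tree and let each internal vertex choose an edge to one child. By Theorem \ref{main}, it suffices to turn a path cover with $m$ edges into a spanning tree with at least $(1-2/t)m$ internal vertices whenever $d\ge(t+1)^2$ and $t\ge3$.

Orient each path, and let every vertex except the first point to its predecessor. Then $m$ vertices are pointed to. We give pointers to the first vertices in phases. A phase begins with any unused path $P_1$. When it has collected $P_1,\ldots,P_j$, let $x$ be the first vertex of $P_j$.

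If $x$ has a neighbor outside these paths, let $x$ point to it. Continue with the path of that neighbor as $P_{j+1}$ if it is unused, and end the phase otherwise.

If $x$ has no such neighbor, the pointers on $P_1,\ldots,P_j$ form a tree with root $x$. The vertices of depth at most $t$ lie on the last $t+1$ of these paths, with at most $t+1$ on each. So $x$ has a neighbor of depth greater than $t$. Let $x$ point to it, and end the phase.

In the end, each component of the pointer graph has exactly one cycle, of length greater than $t$. The $m'\ge m$ vertices which are pointed to have degree at least two, and they include all vertices on cycles. Delete one edge from each of the at most $m'/t$ cycles. At least $(1-2/t)m'$ vertices keep degree at least two. Extend this forest to a spanning tree. \qed
\end{proof}

\section{Conclusion}\label{concl}

One local search approximates MPC to $\frac54+\epsilon$ on digraphs and to $\frac{11}{10}+\epsilon$ on graphs, and thereby improves the ratios for both versions of the traveling salesman problem with distances one and two. The exponent of its running time depends on $\epsilon$ and is very large.

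Three questions remain. First, Corollary \ref{mist} needs a large minimum degree, and we have not proved its ratio for MIST on all graphs. Second, Theorem \ref{count} discards every edge of $B\setminus O$ which is neither a key nor a stem. Using some of these edges in the exchange graph might give better ratios for the same algorithm. Third, it would be interesting to know whether an improvement of logarithmic size can be replaced by a matching computation, which could make the method practical.

\end{document}
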